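\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{maintheorem}{Theorem~\ref{main}}
\numberwithin{equation}{section}

\DeclareMathOperator{\AH}{AH}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\im}{Im}
\newcommand{\hy}{\mathbb{H}}
\newcommand{\Chat}{\hat{\mathbb{C}}}
\newcommand{\gen}{\langle g\rangle}

\begin{document}
\title{Only windows break, uniformly}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Thurston's broken windows theorem bounds the hyperbolic structures on a
$3$-manifold with incompressible boundary, away from its interval bundles.
We prove a uniform version: outside the window, lengths exceed those in a
canonical model by at most a fixed power of the Euler characteristic of the
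boundary. For an acylindrical manifold whose boundary components have
$|\chi|\le x$, the same method bounds the diameter of the skinning map by
$14\log x+C$. This proves a conjecture of Minsky, and the logarithm is the
correct order of growth.
\end{abstract}
\maketitle

\setcounter{section}{-1}
\section{Introduction}

Let $(M,P)$ be an oriented pared $3$-manifold for which
$\partial_0M=\partial M-P$ is non-empty and incompressible. Let $\AH(M,P)$ be
the space of marked hyperbolic manifolds homotopy equivalent to $M$, with cusps
along $P$. The characteristic submanifold of $(M,P)$ gives rise to an interval
bundle, the \emph{window}. Thurston proved that $\AH(M,P)$ is bounded on the
fundamental group of each component of the complement of the window
\cite[Theorem 0.1]{Th}. (His theorem has a second paragraph, about divergent
sequences, which Ohshika has disproved and replaced \cite{Oh2}. We are concerned
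with the first.)

Thurston's proof, like that of Morgan and Shalen \cite{MS}, is a compactness
argument, and the bounds depend on $M$ in an unspecified way. This is also true
of the strengthening by Brock, Bromberg, Canary and Minsky \cite{BBCM}, which
bounds lengths at infinity. The exception is the frame of the window, whose
length is bounded in terms of $\partial_0M$ alone; see \cite[Theorem 1.3]{Th}
and the appendix of \cite{BMNS}. We will get this kind of uniformity on the whole
complement of the window.

A component of that complement will be called a \emph{piece}. A piece is a
thickened torus, or a solid torus whose meridian crosses $\partial_0M$ at least
three times, or is acylindrical. Let $W$ be an acylindrical piece, and let
$A\subset\partial W$ be the union of the annuli along which it meets $P$ or the
rest of $M$. The cores of $A$ cross every essential annulus of $W$, and cross
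every essential disk at least three times \cite[Proposition 2.1]{Th}. Bonahon
and Otal \cite{BO} proved that a multicurve with weights less than $\pi$ is the
bending lamination of a unique geometrically finite structure, provided that it
meets every essential annulus and meets every essential disk with total weight
more than $2\pi$. So $W$ has a unique geometrically finite structure whose convex
core boundary is totally geodesic except along the cores of $A$, where the
interior angle is $\pi/4$. We call this the \emph{model} of $W$, and write
$\ell_W$ for its length function. When $A$ is empty, the model is the structure
with totally geodesic boundary.

Let $x=x(M,P)$ be the largest value of $|\chi(S)|$, where $S$ is a component of
the free boundary of a pared manifold homotopy equivalent to $(M,P)$. Always
$x\le|\chi(\partial M)|$. If $(M,P)$ is acylindrical, only the components of
$\partial_0M$ itself need be considered.

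\begin{theorem}[Only windows break, uniformly]\label{main}
There is a universal constant $C$ such that, for every $(M,P)$ and every
$N\in\AH(M,P)$,
\begin{description}
\item[(a)] $\ell_N(\gamma)\le Cx^{14}\,\ell_W(\gamma)$ for every acylindrical
piece $W$ and every $\gamma\in\pi_1(W)$, and
\item[(b)] the core of every solid torus piece has length at most $Cx$ in $N$.
\end{description}
\end{theorem}

Thickened tori are parabolic, so this contains Thurston's boundedness statement.
The constant does not involve the volume of the model, its injectivity radius, or
the rank of its fundamental group.

When $(M,P)$ is acylindrical there is a companion statement at infinity. A point
of the Teichm\"uller space of $\partial_0M$ determines a geometrically finite
structure. The covers corresponding to the components of $\partial_0M$ are
quasi-Fuchsian, and the \emph{skinning map} $\sigma$ records the conformal
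structures on their other ends. Thurston's bounded image theorem says that
$\sigma$ has bounded image; see \cite{Ke}. Minsky conjectured that the diameter
of the image is bounded in terms of the topology of the boundary
\cite[Conjecture 1.1]{LZ}. Kent bounded it in terms of volume \cite{Ke}, Kent and
Minsky treated boundaries with deep collars \cite{KM}, and Bromberg, Kent and
Minsky gave a uniform bound along thick Teichm\"uller geodesics \cite{BKM}. Luo
and Zhang proved the conjecture for deformations of reflection groups \cite{LZ}.

\begin{theorem}[Uniform bounded image]\label{skin}
There is a universal constant $C$ such that, for every acylindrical $(M,P)$, the
image of $\sigma$ has Teichm\"uller diameter at most $14\log x+C$. For every
$x\ge1$ there is an acylindrical $(M,P)$ with $x(M,P)\le x$ for which the
diameter is at least $\log x-C$.
\end{theorem}

On a disconnected surface we use the maximum of the distances on the components.
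We do not know the best value of the number $14$ in either theorem. The examples
for the lower bound have rank one cusps.

\medskip
The limit set of a model is the complement of a family of round disks, and has
area zero. In a deformed group the disks become \emph{spots}. Almost every path
makes all of its progress inside spots, so its length can be estimated by adding
their diameters. This is the principle of Schramm's transboundary extremal length
\cite{Sch}, which Bonk adapted to carpets \cite{Bo}. Luo and Zhang \cite{LZ} use a
discrete relative of it, and spots also underlie McMullen's study of the
derivative of $\sigma$ \cite{Mc}.

Schramm's method calls for fat spots, whose area is comparable to the square of
their diameter. Ours can be as thin as dendrites. The main step, in
\S\ref{fatness}, is to show that the image of an \emph{enlarged} disk is
nevertheless fat, because the image of its complement is constrained by the
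Gauss--Bonnet theorem. The enlarged disks overlap without bound, and the
Hardy--Littlewood maximal function deals with that. In \S\ref{parallel} we show
that spots cannot run side by side for long; this takes the place of Thurston's
uniform injectivity theorem. The two theorems are deduced in \S\ref{skinning} and
\S\ref{windows}.

We write $a\lesssim b$ if $a\le Cb$ for a universal $C$, and $a\asymp b$ if this
holds in both directions. The letters $c$ and $C$ denote small and large
universal constants.

\section{Disks and spots}\label{spots}

We compare a group $\Gamma_0$ with a subgroup $\Gamma$ of a geometrically finite
group $G$, in two situations. In both, $x\ge1$ is a bound for $|\chi|$ on the
components of $\Omega(G)/G$.
\begin{description}
\item[(W)] The group $G$ has no rank one cusps, and uniformizes a manifold $M$
with incompressible boundary in which no essential annulus is homotopic into a
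boundary torus. An acylindrical piece $W$ is cut off by essential annuli $A$. Its
group in $G$ is $\Gamma$, and $\Gamma_0$ is the group of its model.
\item[(S)] The pared manifold $(M,P)$ is acylindrical, $\Gamma_0$ is its
structure with totally geodesic boundary and cusps along $P$, and $\Gamma=G$ is
a quasiconformal deformation of $\Gamma_0$.
\end{description}

Let $\Lambda$ be the limit set of $\Gamma_0$. It has area zero \cite{Ah}. Each
face of its convex hull spans a plane, which cuts off an open round disk $D$ on
the outside. These are \emph{the disks}, and they cover $\Chat-\Lambda$. Write
$\Gamma_D$ for the stabilizer of $D$, and $D^*=\Chat-\overline D$ for its
exterior, with the hyperbolic metric. Balls in $D^*$ are written $B(b,r)$.

The hull has acute angles, so two planes meet only where their faces do. Thus two
disks have disjoint closures unless they are \emph{adjacent}. In (W) adjacent
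disks overlap in a lens of angle $\pi/4$, and in (S) they are tangent at a
parabolic point. Their common stabilizer is cyclic. We will often use that
\begin{equation}\label{overlap}
\text{no point lies in three closed disks.}
\end{equation}
This is clear in (S). In (W), the outward unit normals of three mutually adjacent
planes have a timelike sum in Minkowski space, since $3-6\cos(\pi/4)<0$, and
\eqref{overlap} follows. The common stabilizer of three such disks fixes this
sum, so it is trivial. The common stabilizer of two disks with disjoint closures
fixes a common perpendicular, so it too is trivial.

\begin{proposition}[Spots]\label{spot prop}
There is a quasiconformal homeomorphism $h$ of the sphere conjugating $\Gamma_0$
to $\Gamma$, and an equivariant assignment to each disk $D$ of a spot $K_D$, the
closure of a Jordan component of $\Omega(G)$, such that
\begin{description}
\item[(a)] $h(\Lambda\cap\partial D)\subset K_D\subset h(\overline D)$, and
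\item[(b)] $h(D^*)/\Gamma_D$ has area at most $2\pi x$ in the hyperbolic metric
of $\Omega_D=\Chat-K_D$.
\end{description}
\end{proposition}

We identify the two groups by $h$. By (b), a subset of $D^*$ which meets each
$\Gamma_D$-orbit at most $k$ times has an image of hyperbolic area at most
$2\pi kx$.

\begin{proof}[Proof of \ref{spot prop}]
In (S), take $K_D=h(\overline D)$ and apply Gauss--Bonnet.

In (W), the lifted annuli cut $\hy^3\cup\Omega(G)$ into a tree of regions. Let
$\tilde W$ be the region stabilized by $\Gamma$, and call the components of
$\tilde W\cap\Omega(G)$ its faces. The two edges of a lifted annulus in the
frontier of $\tilde W$, with the two fixed points of its stabilizer, form a Jordan
curve. Call the domain that it bounds on the side away from $\tilde W$ a lens.
The group $\Gamma$ is geometrically finite \cite[Proposition 7.1]{Mo}, without
rank one cusps. Its Kleinian manifold is $W$ with a product attached along $A$,
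and $\Omega(\Gamma)$ is tiled by the faces and lenses. So there is an equivariant
quasiconformal map $\Omega(\Gamma_0)\to\Omega(\Gamma)$ taking the intersections of
adjacent disks to the lenses. By Marden's isomorphism theorem \cite{Ma}, it extends
to a quasiconformal conjugacy $h$ of the sphere. Each $h(D)$ consists of a face $F$
and the lenses adjoining it.

Let $U$ be the component of $\Omega(G)$ containing $F$, and put $K_D=\overline U$.
The stabilizer of $U$ is quasi-Fuchsian. The two edges of a lifted annulus lie in
different components of $\Omega(G)$, because the annulus is essential. Hence $U$
leaves $\tilde W$ only through annuli adjoining $F$, and never returns. So
$U\subset h(D)$. Since $\Lambda\cap\partial D$ is the limit set of $\Gamma_D$, we
have (a).

Suppose that $k\in G$ preserves $U$ but not $F$. Then $k\tilde W\ne\tilde W$. On
the way from $\tilde W$ to $k\tilde W$, the first annulus crossed adjoins $F$ and
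the last adjoins $kF$. Therefore $kh(D^*)$ lies in a lens adjoining $F$, and is
disjoint from $h(D^*)$. Thus $h(D^*)/\Gamma_D$ embeds in the quotient of
$\Omega_D$ by the stabilizer of $U$, which has area at most $2\pi x$.
\end{proof}

For an arc $\tau$, open or closed, on the sphere of $\Gamma_0$, put
$$X_\tau=h(\tau\cap\Lambda)\cup\bigcup_{V\cap\tau\ne\emptyset}K_V ,$$
the union being over disks $V$.

\begin{proposition}[Chains of spots]\label{chain}
The set $X_\tau$ is connected.
\end{proposition}

\begin{proof}[Proof of \ref{chain}]
Divide $X_\tau$ into two relatively open sets, or colors. Give $z\in\tau$ the
color of $h(z)$ if $z\in\Lambda$, and the color of $K_V$ if $z\in V$. This is
consistent, since the spots of overlapping disks meet. The color is locally
constant off $\Lambda$. Near $z\in\tau\cap\Lambda$, limit points and small disks
have the color of $z$, because $h$ is continuous and
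$K_V\subset h(\overline V)$. Only finitely many disks are not small, by
\eqref{overlap}, and if $z$ is in the closure of one of them, then $h(z)$ is in
its spot. So the color is locally constant everywhere, hence constant.
\end{proof}

Call $\tau$ \emph{typical} if $h(\tau\cap\Lambda)$ has length zero. Quasiconformal
maps are absolutely continuous on almost every line. Hence almost every member of
each family we use (parallel lines, rays, hyperbolic geodesics) is typical. If
$\tau$ is typical and $\phi$ is locally Lipschitz, then the sets $\phi(K_V)$, for
$V$ meeting $\tau$, cover almost all of the interval $\phi(X_\tau)$.

\section{Fatness of enlarged disks}\label{fatness}

By Koebe's one-quarter theorem, if $a,a'\in K_D$, then the hyperbolic metric of
$\Omega_D$ is at least
\begin{equation}\label{koebe}
\frac{|a-a'|}{2|z-a|\,|z-a'|}\,|dz| .
\end{equation}
Let $Q$ be a Euclidean disk in some M\"obius coordinate. We say that $K_D$
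\emph{crosses} $Q$ if it contains the center of $Q$ and is not contained in $Q$.
Areas are Euclidean unless we say otherwise.

\begin{proposition}[Small area cannot cover]\label{cover}
Suppose that $K_D$ crosses $Q$, and that $E\subset Q\cap\Omega_D$ has hyperbolic
area at most $a$, where $a\ge1$. Then $\area(Q-E)\gtrsim\area(Q)/a$.
\end{proposition}

\begin{proof}[Proof of \ref{cover}]
Let $Q$ be the unit disk. The spot meets every circle $|z|=s\le1$. So for small
$\delta$, the $\delta$-neighborhood of $K_D\cap\frac12Q$ has area at least
$c\delta$. In this neighborhood the hyperbolic density is at least $1/(8\delta)$,
by \eqref{koebe}, so $E$ covers area at most $64\delta^2a$. Take
$\delta=c/(128a)$.
\end{proof}

The next statement is Kolmogorov's inequality for the maximal function, in the
form we need. We write $\lambda\Delta$ for the concentric dilate of $\Delta$.

\begin{proposition}[Adding diameters]\label{maximal}
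Let $\Delta_i$ be Euclidean disks of radii $r_i$, contained in a set of area $a$,
with no point in three of them. Let $\mu$ be a measure of total mass $m$. If
$\lambda_i\ge1$ and $\mu(\lambda_i\Delta_i)\ge\lambda_i^2d_i^2$, then
$$\sum r_id_i\lesssim\sqrt{am}.$$
The same holds for data invariant under a discrete group of translations, with
$\lambda_ir_i$ bounded, if $a$, $m$ and the sum are taken modulo the group.
\end{proposition}

\begin{proof}[Proof of \ref{maximal}]
The uncentered maximal function $\mu^*$ is at least $d_i^2/(\pi r_i^2)$ on
$\Delta_i$. So the sum is at most a constant times the integral of $\sqrt{\mu^*}$
over the given set. By the Hardy--Littlewood inequality, $\sqrt{\mu^*}>t$ on a set
of area at most $Cm/t^2$. Finally,
$\int_0^\infty\min(a,Cm/t^2)\,dt\lesssim\sqrt{am}$. For the periodic version,
apply this to a large number of periods.
\end{proof}

\begin{theorem}[Enlarged disks are fat]\label{fat}
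There is a number $\kappa\asymp x^2$ with the following property. For every disk
$D$, every $b\in D^*$ and every $Q$ crossed by $K_D$, there is a $\lambda$ with
$1\le\lambda\le\sqrt\kappa$ and
\begin{equation}\label{F}
\area\bigl(Q-h(B(b,1/\lambda))\bigr)\ge\frac{\lambda^2}{\kappa}\area(Q).
\end{equation}
\end{theorem}

If a disk $V$ is bounded in some M\"obius coordinate, then the complement of
$B(\infty,1/\lambda)\subset V^*$ lies in $3\lambda V$. So when $K_V$ crosses $Q$,
the theorem gives a $\lambda\le\sqrt\kappa$ with
\begin{equation}\label{F'}
\area\bigl(Q\cap h(3\lambda V)\bigr)\ge\frac{\lambda^2}{\kappa}\area(Q).
\end{equation}

The proof is immediate when $b$ lies over the thick part of $D^*/\Gamma_D$. Deep
in a collar, a unit ball covers its image many times, and we will have to feed
the theorem back into itself.

\begin{proof}[Proof of \ref{fat}]
Since $h$ is quasiconformal, the sets $h(B(b,1))$ have bounded hyperbolic diameter
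in $h(D^*)$, and so in $\Omega_D$. By Proposition \ref{cover}, the property holds
for some $\kappa$, which may depend on $h$. It is therefore enough to show that if
it holds for $\kappa\ge C_0x^2$, with $C_0$ large, then it holds for $\kappa/2$.

Fix $D$, $b$ and $Q$. We will show that \eqref{F} holds with $\kappa$ replaced by
$C\max(x\sqrt\kappa,\kappa^{2/3})$, which suffices. If the injectivity radius of
$D^*/\Gamma_D$ at $b$ is at least a small universal constant, then $B(b,1)$ meets
each orbit boundedly often. Its image has hyperbolic area $\lesssim x$, and
Proposition \ref{cover} applies, with $\lambda=1$.

Otherwise $b$ is deep in the Margulis region of a primitive $g\in\Gamma_D$. Choose
a conformal coordinate $\zeta$ in which $D^*$ is a strip $0<\im\zeta<H$ and $g$ is
$\zeta\mapsto\zeta+1$. Here $H=\infty$ if $g$ is parabolic. The Euclidean distance
$y$ from $b$ to the edge of the strip is large. Let $Z$ be the set of points at
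distance more than $y/3$ from the edge. Then $B(b,1)\subset Z$, and
$B(b,1/\lambda)$ has Euclidean diameter $\lesssim y/\lambda$. By the Margulis
lemma, $Z$ is precisely invariant under $\gen$ in $\Gamma_D$.

On the sphere of $\Gamma$, the quotient $T=(\Chat-\Fix g)/\gen$ is a flat torus or
cylinder. Scale it so that its shortest closed geodesic has length $1$, and call
the parallel geodesics \emph{horizontal}. Lift the flat metric to
$\Chat-\Fix g$. The image $E\subset T$ of $h(Z)$ is connected, and has hyperbolic
area at most $2\pi x$.

After replacing $Q$ by a smaller disk of comparable size, still crossed by $K_D$,
we may assume that $10Q$ misses $\Fix g$. The flat metric on $Q$ is then
comparable to a constant multiple of the Euclidean one. So $Q$ contains a
concentric flat disk $Q'$, of some radius $n$, with comparable area. If $n\le1$,
then $Q$ maps to $T$ with bounded multiplicity, $Q\cap h(Z)$ has hyperbolic area
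$\lesssim x$, and Proposition \ref{cover} applies again.

Assume $n>1$. Put $t=\frac14\min(n,\area T)$, so that $t\ge1/5$. For $s\le1$, let
$\beta_s\subset T$ be the open horizontal band of half-width $st$ about the image
of the center of $Q$. Let $m$ be the flat area of $\beta_1-E$. Every point of
$\beta_1$ has $\gtrsim n^2/t$ preimages in $Q'$, so
\begin{equation}\label{band}
\area\bigl(Q-h(B(b,1))\bigr)\gtrsim\frac mt\area(Q).
\end{equation}
There are four cases. The constant $C_1$ is large and universal.

\smallskip
\emph{Case 1: $t\le C_1\sqrt\kappa$.} Apply Proposition \ref{cover} to a concentric
disk of flat radius $\asymp1$ which embeds in $\beta_1$. This gives
$m\gtrsim1/x$, so $m/t\gtrsim1/(x\sqrt\kappa)$, as required.

From now on $t>C_1\sqrt\kappa$, which is much larger than $x$.

\smallskip
\emph{Case 2: $y\le\kappa^{1/3}t$.} The ball $B(b,1/\lambda)$ meets each
$\gen$-orbit $\lesssim1+y/\lambda$ times, and the image of $Q'$ in $T$ has area at
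most $2n$. So $h(B(b,1/\lambda))\cap Q'$ has flat area $\lesssim(1+y/\lambda)n$.
For $\lambda=C\kappa^{1/3}$ this is less than half the area of $Q'$. Thus
\eqref{F} holds with $C\kappa^{2/3}$ in place of $\kappa$.

\smallskip
\emph{Case 3: the image of $K_D-\Fix g$ in $T$ leaves $\beta_{1/4}$.} The image is
connected, so it meets every horizontal circle in a sub-band of $\beta_1$ of area
$t/4$. On this sub-band the hyperbolic metric is at least $c$ times the flat
metric, by \eqref{koebe}. Hence $m\ge t/4-Cx\gtrsim t$. This case includes all
parabolic $g$, for then $K_D$ contains a horodisk.

\smallskip
\emph{Case 4: $y>\kappa^{1/3}t$, and the image of $K_D-\Fix g$ lies in
$\beta_{1/4}$.} Now $T$ is a torus. The spot contains a $g$-invariant line, which
projects to a closed curve in $\beta_{1/4}$ disjoint from $E$. So the horizontal
circles represent $g^{\pm1}$. If $E$ misses one of the two components of
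$\beta_{1/2}-\beta_{1/4}$, then $m\ge t/4$ and we are done. If it meets both, it
contains a path between them. This path cannot cross the closed curve just found,
so it goes the other way around the torus, across the annulus $R=T-\beta_{1/2}$.

A disk other than $D$ which is invariant under a power of $g$ must be adjacent to
$D$ along the axis of $g$. If there is one, choose $\zeta$ so that it meets $D^*$
in $\im\zeta>H/4$. Note that $H/4\ge y/2$. Consider the horizontal lines $\tau$
with $y/12\le\im\zeta\le y/6$. If a disk $V$ meets one of them, then $V$, $gV$ and
$g^2V$ are distinct, so by \eqref{overlap} $V$ contains no three points
$\zeta,\zeta+1,\zeta+2$. It is round in the coordinate $e^{\pi\zeta/H}$, which has
bounded distortion at scale $y/24$ near the lines. Therefore its diameter $r_V$ in
the $\zeta$-plane is $\lesssim1$. As $y$ is much larger than $\sqrt\kappa$, the
dilate $3\sqrt\kappa V$, taken in that coordinate, is nearly round and lies in the
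strip $\Sigma=\{0<\im\zeta<y/3\}$. In particular $X_\tau\subset h(\Sigma)$, which
is disjoint from $h(Z)$.

Each $X_\tau$ has a point over $\beta_{1/2}$. For if not, it lies in the preimage
of $R$, a strip on which $g$ acts as a translation. Being connected and invariant,
it must then meet a lift of the path in $E$ across $R$, which is impossible.

Let $d_V$ be the minimum of $1$ and the flat diameter of $K_V$ if $K_V$ has a point
over $\beta_{3/4}$, and let $d_V=0$ otherwise. For typical $\tau$,
\begin{equation}\label{line}
\sum_{V\cap\tau\ne\emptyset,\ V\bmod g}d_V\ge\frac14 .
\end{equation}
To see this, take a point of $X_\tau$ over $\beta_{1/2}$. The flat distance from
this point takes almost every value in $[0,1/4]$ on spots of the chain. If one of
the spots involved has diameter at least $1/4$, we have \eqref{line}. If not, no
two of them are translates under $\gen$, and their diameters add up to at least
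$1/4$.

For a subset of $\Sigma$, let $\mu$ be the flat area of the part of its image which
lies over $\beta_1$. This measure is $g$-invariant, with mass at most $m$ per
period. When $d_V>0$, the spot $K_V$ crosses a disk over $\beta_1$ of flat radius
$\asymp d_V$. We are assuming the theorem for $\kappa$, so \eqref{F'} gives
$$\mu(3\lambda_VV)\gtrsim\lambda_V^2d_V^2/\kappa$$
for some $\lambda_V\le\sqrt\kappa$. Integrate \eqref{line} over the lines, and
apply Proposition \ref{maximal} to round disks inscribed in the $V$. The result is
$$y\lesssim\sum_{V\bmod g}r_Vd_V\lesssim\sqrt{\kappa ym}.$$
Thus $m\gtrsim y/\kappa>\kappa^{-2/3}t$, and \eqref{band} finishes the proof.
\end{proof}

\section{Parallel spots}\label{parallel}

A disk $V$ whose closure misses $\overline D$ is a hyperbolic ball in $D^*$. A disk
tangent to $D$ is a horoball. We want to enlarge $V$ enough to make its image fat,
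while keeping control of its overlaps with its translates.

\begin{proposition}[Enlarging a disk]\label{enlarge}
If $\overline V$ and $\overline D$ are disjoint, there is a ball
$V^+\subset D^*$, concentric with $V$, such that
\begin{description}
\item[(a)] $V^+$ meets each $\Gamma_D$-orbit $\lesssim x^2$ times,
\item[(b)] $\area(Q\cap h(V^+))\gtrsim x^{-3}\area(Q)$ whenever $K_V$ crosses $Q$,
and
\item[(c)] if $V$ has radius $r\le c/x$, then $V^+$ has radius at most
$Cxr\le1$.
\end{description}
If $V$ is tangent to $D$, with common stabilizer $\gen$, there is a horoball $V^+$
for which $V^+/\gen$ maps to $D^*/\Gamma_D$ with bounded multiplicity, and for
which {\rm(b)} holds whenever $Q$ embeds modulo $\gen$.
\end{proposition}

\begin{proof}[Proof of \ref{enlarge}]
If $r\le c/x$, make $D^*$ the unit disk with $V$ centered at $0$, and put
$V^+=3\sqrt\kappa V$. Then (c) is clear, and (b) follows from \eqref{F'}. If a
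point $z$ lies in $kV^+$, with $k\in\Gamma_D$, then $kV$ lies within $Cxr$ of $z$.
Distinct $k$ give distinct disks, so (a) follows from \eqref{overlap} by comparing
areas.

Otherwise take the circle whose reflection exchanges $V$ and $D$, and let
$V^+\supset V$ and $D^+\supset D$ be its two sides. Every point of $V^+$ is within
hyperbolic distance $\log2$ of $V$. So if $z\in kV^+$, then $kV$ contains a ball of
radius $c/x$ at bounded distance from $z$, and (a) follows as before. By symmetry,
$h(D^+)$ has hyperbolic area $\lesssim x^3$ in $\Omega_V$. Proposition \ref{cover}
gives (b).

In the tangent case the same construction works. Now $kV$ contains a ball of
radius $1$ at bounded distance from $z$, and we count cosets $k\gen$.
\end{proof}

\begin{proposition}[Spots separate]\label{separate}
In situation {\rm(W)}, consider two disks with disjoint closures, or three mutually
adjacent disks. If each of their spots meets both boundary circles of the annulus
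$1\le|z|\le e^L$, then $L\lesssim x^6$.
\end{proposition}

\begin{proof}[Proof of \ref{separate}]
We may assume that $L$ is large. By \eqref{koebe}, the complement of each of the
spots has hyperbolic density $\gtrsim1/|z|$ on $1\le|z|\le e^L/2$.

For a pair $D,V$, this annulus contains $\gtrsim L$ disjoint disks crossed by
$K_V$, each with radius a tenth of the modulus of its center. By Proposition
\ref{enlarge}(b), each contributes $\gtrsim x^{-3}$ to the hyperbolic area of
$h(V^+)$ in $\Omega_D$. By (a), this area is $\lesssim x^3$.

A triple $D_1,D_2,D_3$ is unique up to M\"obius transformations. By
\eqref{overlap}, the sphere is covered by three compact sets $E_i\subset D_i^*$,
chosen once and for all. If $z\in kE_1$, with $k\in\Gamma_{D_1}$, then $kD_2$ and
$kD_3$ both contain balls of definite radius at bounded distance from $z$ in
$D_1^*$. There are boundedly many such pairs of disks, and the pair determines $k$.
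So $h(E_1)$ has hyperbolic area $\lesssim x$ in $\Omega_{D_1}$, and likewise for
the other two. The three images cover the annulus, so $L\lesssim x$.
\end{proof}

\section{Uniform boundedness of skinning maps}\label{skinning}

In this section we are in situation (S). Fix a disk $D$. The surface
$Y=\Omega_D/\Gamma_D$ is a component of the skinning surface of $\Gamma$, and
$Y_0=D^*/\Gamma_D$ is the corresponding surface for $\Gamma_0$.

\begin{theorem}[Extremal lengths bounded]\label{ext}
For every essential, non-peripheral simple closed curve $\alpha$,
$$\Ext_Y(\alpha)\lesssim x^{14}\Ext_{Y_0}(\alpha).$$
\end{theorem}

\begin{proof}[Proof of \ref{ext}]
Let $q$ be the Jenkins--Strebel differential of area $1$ on $Y$ with a single
cylinder, in the class of $\alpha$ \cite{St}. Its circumference $L$ satisfies
$L^2=\Ext_Y(\alpha)$, and every curve homotopic to $\alpha^n$ has $|q|$-length at
least $nL$. Lift $q$ to $\Omega_D$. Let $f$ be the ratio of $|q|^{1/2}$ to the
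hyperbolic metric, and let $f_*(z)$ be the supremum of $f$ on the unit ball about
$z$. By the mean value inequality, $f_*(z)^2$ is at most a constant times the
integral of $f^2$ over the ball of radius $2$. Hence $\int_Yf_*^2\lesssim1$. Let
$\mu$ be the pullback by $h$ of $f_*^2$ times hyperbolic area. It is an invariant
measure on $D^*$, of mass $\lesssim1$ on $Y_0$.

For a disk $V\ne D$, let $\delta_V$ be the diameter of $K_V\cap\Omega_D$ in the
$|q|$-metric of $\Omega_D$. We claim that
\begin{equation}\label{delta}
\delta_V^2\lesssim x^9\mu(V^+)\ \text{ if $V$ is not tangent to $D$},
\qquad \delta_V\lesssim x^{11/2}\ \text{ always.}
\end{equation}

Suppose that $V$ is not tangent to $D$. Let $\epsilon$ be $c$ times the minimum of
$1$ and the hyperbolic diameter of $K_V$. Choose a maximal $\epsilon$-separated set
$z_1,\dots,z_k$ in $K_V$. By Koebe's distortion theorem there are disjoint round
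disks $Q_j$ centered at $z_j$, of hyperbolic size $\asymp\epsilon$, crossed by
$K_V$. The set $h(V^+)$ has hyperbolic area $\gtrsim x^{-3}\epsilon^2$ in each of
them, and $\lesssim x^3$ in all. So $k\lesssim x^6$ if $K_V$ has diameter at least
$1$; otherwise $k\lesssim1$. Let $s_j$ be the supremum of $f$ on the
$\epsilon$-ball about $z_j$. These balls cover the connected set $K_V$, and
$f_*\ge s_j$ on $Q_j$. Therefore
$$\delta_V^2\lesssim\Bigl(\sum\epsilon s_j\Bigr)^2\le k\sum\epsilon^2s_j^2
\lesssim x^9\mu(V^+).$$
Since $\mu(V^+)\lesssim x^2$, both assertions follow.

If $V$ is tangent to $D$, take a standard neighborhood of the corresponding cusp of
$Y$, and its $g$-invariant lift. This horoball has $|q|$-diameter $\lesssim1$,
because $q$ has area $1$ and at worst a simple pole. Run the preceding argument in
$\Omega_D/\gen$, with $\epsilon=c$, on the part of $K_V/\gen$ outside the cusp
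neighborhood. Now $h(V^+)/\gen$ has hyperbolic area $\lesssim x$, and
$\mu(V^+/\gen)\lesssim1$. We get $k\lesssim x^4$, and every point of $K_V$ is
within $|q|$-distance $Cx^{7/2}$ of the horoball. This proves \eqref{delta}.

Next let $p,p'\in D^*$ be at distance at most $1$. Choose independent uniform
random points in $B(p,1)$ and $B(p',1)$, and join them by a geodesic segment
$\tau$. The line containing $\tau$ has bounded density with respect to the
invariant measure on lines. So $\tau$ is almost surely typical, and it meets a disk
of radius $r_V$ with probability $\lesssim\min(r_V,1)$. Only disks meeting $B(p,2)$
matter. For those with $r_V\le c/x$, use \eqref{delta} and Proposition
\ref{maximal}, in the Poincar\'e disk centered at $p$, with $\lambda\asymp x$:
$$\sum r_V\delta_V\lesssim x^{11/2}\mu(B(p,4))^{1/2}.$$
For the others, $\sum\min(r_V,1)^2\lesssim1$, so $\sum\min(r_V,1)\lesssim x$. Thus
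the expected value satisfies
\begin{equation}\label{expect}
\mathbb E\sum_{V\cap\tau\ne\emptyset}\delta_V\lesssim
x^{13/2}\bigl(1+\mu(B(p,4))^{1/2}\bigr).
\end{equation}

Put $w(p)=1+\mu(B(p,5))^{1/2}$. This is a function on $Y_0$, and
$\int_{Y_0}w^2\lesssim x$ by Fubini's theorem. Take any rectifiable curve on $Y_0$
in the class $\alpha$. Lift $n$ turns of it, with $n$ large, and divide the lift
into arcs of length between $1/2$ and $1$. Replace the division points by random
points as above, independently, except that the last is the image of the first
under $\alpha^n$. Join them by geodesics. The endpoints of the image of this
polygon under $h$ are at $|q|$-distance at least $nL$. By Proposition \ref{chain}
and the remark after it, $nL$ is almost surely at most the sum, over the sides
$\tau$, of $\sum_{V\cap\tau\ne\emptyset}\delta_V$. By \eqref{expect},
$$L\lesssim x^{13/2}\int w\,ds ,$$
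the integral being over the given curve. Using $w\,ds$ as a test metric, we
conclude that $\Ext_{Y_0}(\alpha)\gtrsim L^2/x^{14}$.
\end{proof}

\begin{proof}[Proof of \ref{skin}]
By Kerckhoff's formula \cite{Kf}, the Teichm\"uller distance between $Y_0$ and $Y$
is $\frac12\log\sup_\alpha\Ext_Y(\alpha)/\Ext_{Y_0}(\alpha)$. This is at most
$7\log x+C$, which gives the upper bound.

For the lower bound, let $n\ge200$ be a multiple of $8$. Draw unit circles centered
at $(-2j,\pm2)$ and $(-2j,\pm4)$, for $0\le j\le n/2-3$. At the right end add the
two circles of radius $2$ centered at $(3,\pm2)$, and the two of radius $R$
centered at $(a,\pm R)$, where
$$a=15+4\sqrt{15},\qquad R=(a-3)^2/8\approx94.5.$$
These values solve $(a-3)^2=8R$ and $a^2=10R-15$, so the upper large circle is
tangent to the circles centered at $(3,2)$ and $(0,4)$. Close up the left end
symmetrically. We obtain a packing made of an inner and an outer necklace, of $n$
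circles each, whose tangency graph is the prism over an $n$-gon.

This graph is $3$-connected. So the orientation-preserving subgroup of the group
generated by reflections in the circles uniformizes an acylindrical pared
manifold, and all packings with this marked plane graph give quasiconformally
conjugate groups \cite{LLM}. The boundary components are the doubles of the
interstices, so $x(M,P)=n-2$. The skinning surface of the outer interstice is the
double of the polygon $\Pi$ enclosed by the outer necklace.

Make $\Pi$ a quadrilateral by dividing the necklace into four arcs of $n/4$
circles, one of them centered in the top row. The top and bottom sides are joined
by vertical segments of length at most $8$, over a width of $n/2$. So the curves
joining these sides have modulus at least $n/16$. Now shift the labels on both
necklaces by $n/4$. In the resulting marked packing, the corresponding family has
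modulus at most $16/n$. The Teichm\"uller map between the two doubled polygons
commutes with their reflections, by uniqueness. Its dilatation is therefore at
least $(n/16)^2$, and the distance is at least $\log(n/16)$.

For large $x$, take the largest admissible $n\le x+2$. For bounded $x$ the
assertion is trivial once $C$ is large.
\end{proof}

\section{Proof that only windows break, uniformly}\label{windows}

We first treat groups without rank one cusps.

\begin{proposition}[Acylindrical pieces bounded]\label{acyl}
In situation {\rm(W)}, the translation lengths $\ell$ and $\ell_0$ of an element
$\gamma$ in $\Gamma$ and $\Gamma_0$ satisfy $\ell\lesssim x^{14}\ell_0$.
\end{proposition}

\begin{proof}[Proof of \ref{acyl}]
We may assume that $\gamma$ is loxodromic, with fixed points $0$ and $\infty$ on
both spheres. Replace $\gamma$ by its square. Then, by \eqref{overlap}, a disk
whose closure contains $0$ or $\infty$ is an invariant half-plane. There are at
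most two of these, and if there are two they are adjacent.

Let $r_V$ be the diameter of $V$ in the metric $|dz|/|z|$, and let $I_V$ be the
interval of values of $\log|z|$ on $K_V$. Call $V$ \emph{small} if
$r_V\le r_0=cx^{-4}$, and \emph{large} otherwise. The quotient torus of the model
has area $2\pi\ell_0$. So modulo $\gamma$ there are $\lesssim\ell_0/r_0^2$ large
disks which are not invariant.

Call a real number $t$ \emph{bad} if it lies in $I_V$ for all members $V$ of a pair
or triple of large disks as in Proposition \ref{separate}. The member whose
interval has the greatest left endpoint is not invariant, and $t$ is within $Cx^6$
of that endpoint. Hence the bad set has measure $\lesssim x^{14}\ell_0$ in each
period of length $\ell$.

If $t$ is not bad, then at most two large disks have $t\in I_V$, and if there are
two they are adjacent. The rays from $0$ which meet them fill an angle of at most
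$7\pi/4$. Indeed, each disk subtends an angle of at most $\pi$, symmetric about its
center. If two adjacent disks have centers $a,a'$ and radii $r\le|a|$,
$r'\le|a'|$, then
$$|a-a'|^2=r^2+r'^2+2rr'\cos(\pi/4),$$
so the angle between $a$ and $a'$ is at most $3\pi/4$. Half-planes follow by
passing to a limit.

Apply Proposition \ref{chain} to the closed rays from $0$ to $\infty$. For almost
every $t$, almost every ray meets some $V$ with $t\in I_V$. So for almost every $t$
which is not bad, the small disks with $t\in I_V$ have $\sum r_V\ge\pi/4$.
Integrating over a period,
\begin{equation}\label{level}
\frac\pi4\bigl(\ell-Cx^{14}\ell_0\bigr)\le
\sum_{V\text{ small},\ V\bmod\gamma}r_V|I_V| .
\end{equation}

Let $\mu$ be the pullback by $h$ of the area of $|dz|/|z|$. Its mass modulo
$\gamma$ is $2\pi\ell$. Since $\sqrt\kappa\,r_0$ is small, the dilates of small
disks used below are nearly round in the coordinate $\log z$. If $|I_V|\le1$, then
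$K_V$ crosses a disk of size $\asymp|I_V|$ in that coordinate, and \eqref{F'} gives
$\mu(3\lambda_VV)\gtrsim\lambda_V^2|I_V|^2/\kappa$. By Proposition \ref{maximal},
these disks contribute $\lesssim x\sqrt{\ell_0\ell}$ to \eqref{level}.

If $|I_V|>1$, then $K_V$ crosses $\gtrsim|I_V|$ disjoint disks of size $\asymp1$,
so $|I_V|\lesssim\kappa\,\mu(3\sqrt\kappa V)$. Among the disks with
$r/2<r_V\le r$, the dilates $3\sqrt\kappa V$ cover each point $\lesssim\kappa$
times. Summing over $r=2^{-j}r_0$, we find that these disks contribute
$\lesssim\kappa^2r_0\ell$. This is less than $\pi\ell/8$ if the constant in $r_0$
is small.

We are left with $\ell\lesssim x^{14}\ell_0+x\sqrt{\ell_0\ell}$, and the
proposition follows.
\end{proof}

\begin{proposition}[Solid tori bounded]\label{solid}
For $M$ and $G$ as in {\rm(W)}, the core of a solid torus piece has length at most
$12x$.
\end{proposition}

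\begin{proof}[Proof of \ref{solid}]
Let the core fix $0$ and $\infty$. As in the proof of Proposition \ref{spot prop},
$\mathbb C-\{0\}$ is tiled by faces and lenses. They alternate, and there are at
least three faces $F_1,F_2,F_3$. All faces have the same stabilizer, generated by a
power $g$ of the core. Let $E_i$ be the complement of the closure of $F_i$ and its
two lenses. The same proof shows that $E_i/\gen$ has area at most $2\pi x$ in the
hyperbolic metric of the complement of the spot containing $F_i$. That spot
contains $0$ and $\infty$, so this metric is at least $|dz|/(2|z|)$. No lens
adjoins all three faces, so the $E_i$ cover almost all of the plane. Hence
$2\pi\ell(g)\le4\cdot3\cdot2\pi x$.
\end{proof}

It remains to reduce the main theorem to these two propositions. We recall its
statement.

\begin{maintheorem}
There is a universal constant $C$ such that, for every $(M,P)$ and every
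$N\in\AH(M,P)$,
\begin{description}
\item[(a)] $\ell_N(\gamma)\le Cx^{14}\,\ell_W(\gamma)$ for every acylindrical
piece $W$ and every $\gamma\in\pi_1(W)$, and
\item[(b)] the core of every solid torus piece has length at most $Cx$ in $N$.
\end{description}
\end{maintheorem}

\begin{proof}[Proof of \ref{main}]
Lengths are continuous on $\AH(M,P)$. By the density theorem \cite{BCM}, the
geometrically finite manifolds whose only cusps correspond to $P$ are dense, so we
may assume that $N$ is one of them. It uniformizes a pared manifold homotopy
equivalent to $(M,P)$. By Johannson's theorem \cite{Jo}, the homotopy equivalence
can be deformed to preserve the characteristic submanifolds and to be a
homeomorphism on their complements. It therefore matches pieces with pieces and
preserves the models, up to orientation. In view of the definition of $x$, we may
assume that $N$ uniformizes $(M,P)$ itself.

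Fix a piece $W$. We may assume that it is not homotopic into $P$, since in that
case all of its lengths vanish. Cut $M$ along every frontier annulus of the
characteristic submanifold which is homotopic into $P$. Keep the component
containing $W$, and add the new annuli to $P$. The corresponding subgroup is
geometrically finite, $|\chi|$ has not increased on any boundary component, and no
non-peripheral curve of the free boundary is now parabolic.

To each annulus of $P$, attach the product of a one-holed torus with an interval.
Call the result $M^+$. Its boundary is incompressible, and none of its essential
annuli is homotopic into a torus. A boundary component of $M^+$ is either a torus
or a former free boundary component with its holes capped by one-holed tori. A
surface of negative Euler characteristic has at most $3|\chi|$ holes, so the new
components have $|\chi|\le4x$. The piece $W$ is cut off in $M^+$ by essential
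annuli, and if it is acylindrical it has the same model as before.

Place a Fuchsian punctured torus group far out in each rank one cusp. By Maskit's
first combination theorem \cite{Mk}, this extends our group to a geometrically
finite uniformization of $M^+$. Such a group is an algebraic limit of geometrically
finite uniformizations of $M^+$ without rank one cusps \cite{Oh1}. Propositions
\ref{acyl} and \ref{solid} apply to these, with $4x$ in place of $x$, and the
inequalities pass to the limit.
\end{proof}

\begin{thebibliography}{BBCM}

\bibitem[Ah]{Ah} L. V. Ahlfors, \emph{Fundamental polyhedrons and limit point sets
of Kleinian groups}, Proc. Nat. Acad. Sci. U.S.A. 55 (1966).

\bibitem[BO]{BO} F. Bonahon and J.-P. Otal, \emph{Laminations mesur\'ees de
plissage des vari\'et\'es hyperboliques de dimension 3}, Ann. of Math. 160 (2004).

\bibitem[Bo]{Bo} M. Bonk, \emph{Uniformization of Sierpi\'nski carpets in the
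plane}, Invent. Math. 186 (2011).

\bibitem[BBCM]{BBCM} J. Brock, K. Bromberg, R. Canary and Y. Minsky,
\emph{Windows, cores and skinning maps}, Ann. Sci. \'Ec. Norm. Sup\'er. 53 (2020).

\bibitem[BCM]{BCM} J. Brock, R. Canary and Y. Minsky, \emph{The classification of
Kleinian surface groups, II: The ending lamination conjecture}, Ann. of Math. 176
(2012).

\bibitem[BMNS]{BMNS} J. Brock, Y. Minsky, H. Namazi and J. Souto, \emph{Bounded
combinatorics and uniform models for hyperbolic 3-manifolds}, J. Topol. 9 (2016).

\bibitem[BKM]{BKM} K. Bromberg, A. Kent and Y. Minsky, \emph{Skinning bounds along
thick rays}, J. Topol. Anal. 13 (2021).

\bibitem[Jo]{Jo} K. Johannson, \emph{Homotopy equivalences of 3-manifolds with
boundaries}, Lecture Notes in Math. 761, Springer, 1979.

\bibitem[Ke]{Ke} A. Kent, \emph{Skinning maps}, Duke Math. J. 151 (2010).

\bibitem[KM]{KM} A. Kent and Y. Minsky, \emph{Thick-skinned 3-manifolds}, Geom.
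Funct. Anal. 24 (2014).

\bibitem[Kf]{Kf} S. Kerckhoff, \emph{The asymptotic geometry of Teichm\"uller
space}, Topology 19 (1980).

\bibitem[LLM]{LLM} R. Lodge, Y. Luo and S. Mukherjee, \emph{Circle packings,
kissing reflection groups and critically fixed anti-rational maps},
arXiv:2007.03558.

\bibitem[LZ]{LZ} Y. Luo and Y. Zhang, \emph{Disk patterns, quasi-duality and the
uniform bounded diameter conjecture}, arXiv:2408.10344.

\bibitem[Ma]{Ma} A. Marden, \emph{The geometry of finitely generated Kleinian
groups}, Ann. of Math. 99 (1974).

\bibitem[Mk]{Mk} B. Maskit, \emph{Kleinian groups}, Springer, 1988.

\bibitem[Mc]{Mc} C. McMullen, \emph{Iteration on Teichm\"uller space}, Invent.
Math. 99 (1990).

\bibitem[Mo]{Mo} J. Morgan, \emph{On Thurston's uniformization theorem for
three-dimensional manifolds}, in The Smith conjecture, Academic Press, 1984.

\bibitem[MS]{MS} J. Morgan and P. Shalen, \emph{Degenerations of hyperbolic
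structures, III}, Ann. of Math. 127 (1988).

\bibitem[Oh1]{Oh1} K. Ohshika, \emph{Realising end invariants by limits of
minimally parabolic, geometrically finite groups}, Geom. Topol. 15 (2011).

\bibitem[Oh2]{Oh2} K. Ohshika, \emph{Thurston's broken windows only theorem
revisited}, arXiv:2306.10254.

\bibitem[Sch]{Sch} O. Schramm, \emph{Transboundary extremal length}, J. Anal.
Math. 66 (1995).

\bibitem[St]{St} K. Strebel, \emph{Quadratic differentials}, Springer, 1984.

\bibitem[Th]{Th} W. P. Thurston, \emph{Hyperbolic structures on 3-manifolds, III:
Deformations of 3-manifolds with incompressible boundary}, arXiv:math/9801058.

\end{thebibliography}
\end{document}
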